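# Renormalisation and global solutions of singular stochastic PDEs with memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct renormalised solutions of semilinear stochastic PDEs with a Caputo time derivative. The construction covers equations of generalised KPZ type and of $\Phi^4$ type in the whole subcritical regime. It allows Gaussian noises with long-range correlations, and the counterterms do not depend on time. For the time-fractional KPZ and $\Phi^4$ equations we also prove that the solutions do not explode. In particular, the KPZ equation on the circle and the $\Phi^4_3$ equation, driven by space-time white noise, have global renormalised solutions for every order $\alpha\in(2/3,1)$.

## 1 Introduction

Fractional time derivatives describe transport which is slowed down by trapping or by a medium with memory [16]. When such a system is nonlinear and subject to rough noise, its equation is often classically ill-posed. A basic example is the time-fractional Kardar–Parisi–Zhang (KPZ) equation
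$$
\partial_t^\alpha u=\Delta u+|\nabla u|^2+\xi,\qquad 
\partial_t^\alpha u(t):=\frac{1}{\Gamma(1-\alpha)}\,\partial_t\int_0^t\frac{u(t')-u(0)}{(t-t')^{\alpha}}\,dt', \tag{1.1}
$$
where $\alpha\in(0,1)$ and $\xi$ is space-time white noise. Replacing $|\nabla u|^2$ by $-u^3$ gives Ginzburg–Landau dynamics with memory, cf. [2].

Time-fractional equations which can be treated by Itô calculus have been studied extensively, see e.g. [6, 17]. For $\alpha=1$, singular equations are covered by regularity structures [11, 3], paracontrolled distributions [9] and renormalisation group methods [14, 7]. These theories do not apply to (1.1) as they stand. Its Green function is singular along the whole time axis, the solution cannot be restarted, and there is no Cole–Hopf transform.

The closest earlier results are recent. Kuo and Matetski [13] solve fractional systems of Burgers type by rough path methods, for solutions of spatial regularity above $1/3$. They name the time-fractional KPZ equation as the problem towards which their work is a first step. Zhang and Yin [23] use first-order paracontrolled calculus for Burgers-type equations, which for the Laplacian and white noise requires $\alpha>6/7$. They also solve the two-dimensional generalised Anderson model locally in time. To our knowledge, neither (1.1) nor the $\Phi^4_3$ equation with memory has been solved for any $\alpha<1$, even locally.

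The aim of this article is to solve these equations in the whole subcritical regime. Our main result, Theorem 5.1, states that the mollified and renormalised solutions of a general class of equations with memory converge in probability up to a maximal time. It also states that this time is infinite for the KPZ and $\Phi^4$ nonlinearities. For (1.1) on the circle this covers all $\alpha\in(2/3,1)$, and $\alpha=2/3$ is the scaling critical value. We restrict ourselves to scalar equations on the torus with smooth initial data, so the systems and the rough data of [13] are not included.

We use Duch's flow equation approach [7], with the elementary differentials of Chandra and Ferdinand [4] and a truncated flow as in [8]. Three features adapt it to memory.

* The Green function is decomposed along the *space-time* semigroup generated by the full linear operator, cf. the use of a space-time semigroup in [20]. The pieces are smooth, positive and causal, but they only have moments below the order of the operator. Subcriticality turns out to require exactly these moments.
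* The fluctuations are estimated by the Gaussian Poincaré inequality, as is done for regularity structures in [15, 12], rather than by cumulants. The heavy tails cause no difficulty in this step.
* The system is never stationary, and we obtain constant counterterms by comparing different starting times.

For the global bounds we use the maximum principle at a scale which depends on the solution. This idea goes back to work on the $\Phi^4$ equation without memory [18, 5, 8]. In the KPZ case we combine a comparison argument with a Liouville theorem. For global results without the Cole–Hopf transform when $\alpha=1$, see [10, 24, 22].

*Plan of the paper:* Section 2 introduces the kernels and norms. Section 3 contains the pathwise local and global theory. The random input which it requires is constructed in Section 4. The main theorem and examples are given in Section 5, and two auxiliary lemmas are proved in Appendix A.

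### 1.1 Setting up the equation

Let $\alpha\in(0,1)$, $\sigma\in(1,2]$ and $d\ge1$, and put $s:=\sigma/\alpha$ and $D:=s+d$. We consider
$$
\partial_t^\alpha u+(-\Delta)^{\sigma/2}u=f(u,\nabla u)+g(u)\xi\quad\text{on }(0,\infty)\times\mathbb T^d,\qquad u(0)=u_0\in C^\infty(\mathbb T^d), \tag{1.2}
$$
with $f,g\not\equiv0$, under the following assumptions.

**(A)** The noise $\xi$ is a centred stationary Gaussian distribution on $\mathbb R\times\mathbb T^d$. There is $\beta>0$ such that
$$\mathbb E|\xi(\psi)|^2\lesssim\mu^{2(D-\beta)}\|\psi\|_\infty^2$$
for all $\mu\in(0,1]$ and all smooth $\psi$ supported in a translate of $[0,\mu^s]\times[0,\mu]^d$.

**(B)** If $\beta<\sigma$, then $g$ is smooth and $\mathcal P$ denotes the polynomials in $\nabla u$ with coefficients depending smoothly on $u$. If $\beta\ge\sigma$, then $g$ is constant and $\mathcal P$ denotes the polynomials in $(u,\nabla u)$. We have $f\in\mathcal P$, and each monomial of $f$, of degree $l_0$ in $u$ and $l_1$ in $\nabla u$, satisfies
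$$
l_0(\beta-\sigma)_++l_1(\beta-\sigma+1)_+<\beta. \tag{1.3}
$$
The first term is read as zero if $\beta<\sigma$.

**(C)** If $\beta\ge\sigma$, then either $f$ is odd in $(u,\nabla u)$, or the left-hand side of (1.3) is smaller than $\sigma$ for each monomial.

Thus $\xi$ has regularity just below $-\beta$, and (1.3) is subcriticality. Assumption (C) is only used to control the initial layer. It is no restriction for the generalised KPZ and $\Phi^4$ equations.

## 2 The space-time semigroup and scale-dependent bounds

Functions on $\mathbb T^d$ are viewed as periodic functions on $\mathbb R^d$. We work on $(-\infty,T]\times\mathbb R^d$ for a horizon $T\ge1$, on which constants may depend. The supremum norm on $(-\infty,t]\times\mathbb R^d$ is denoted by $\|\cdot\|_t$. We write $\mathbf 1_+$ and $\mathbf 1_-$ for the indicators of $\{t>0\}$ and $\{t\le0\}$.

On $\mathbb Y:=[0,\infty)\times\mathbb R^d$ we put $\|(t,x)\|:=t^{1/s}+|x|$ and define the dilation $\mu(t,x):=(\mu^st,\mu x)$. A space-time multi-index has length $|k|:=sk_0+k_1+\dots+k_d$. Finally, $\nabla_0:=\mathrm{Id}$ and $\langle0\rangle:=0$, while $\nabla_i:=\partial_{x_i}$ and $\langle i\rangle:=1$ for $1\le i\le d$.

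For $q>0$ let $p_q$ be the probability density on $\mathbb Y$ with Laplace–Fourier transform $\exp(-q(\lambda^\alpha+|\eta|^\sigma))$. It is the product of a one-sided stable density in $t$ and an isotropic stable density in $x$. These kernels form a convolution semigroup with generator $-L$, where
$$
Lv(t,x)=\frac{\alpha}{\Gamma(1-\alpha)}\int_0^\infty\frac{v(t,x)-v(t-t',x)}{t'^{1+\alpha}}\,dt'+(-\Delta)^{\sigma/2}v(t,x).
$$
On functions vanishing for $t\le0$, this is the linear operator in (1.2). Its Green function is
$$
G=\int_0^\infty p_q\,dq=\int_0^\infty\dot G_\mu\frac{d\mu}\mu,\qquad \dot G_\mu:=\sigma\mu^\sigma P_\mu,\qquad P_\mu:=p_{\mu^\sigma}.
$$
We have $P_\mu(\mu y)=\mu^{-D}P_1(y)$. The classical bounds on stable densities (see [25, 1]; spatial derivatives follow by subordination to the Gaussian) say that $P_1$ is smooth on $\mathbb R^{1+d}$ with
$$
|\partial^kP_1(t,x)|\lesssim_k \varpi(t,x):=\mathbf 1_{t\ge0}(1+t)^{-1-\alpha}(1+|x|)^{-d-\sigma}. \tag{2.1}
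$$
Note that $\int\|y\|^\theta\varpi(y)\,dy<\infty$ for $0\le\theta<\sigma$. By scaling,
$$
\int|\nabla_iG(t,x)|\,dx\lesssim t^{\alpha(1-\langle i\rangle/\sigma)-1}. \tag{2.2}
$$

For bounded $F$ vanishing for $t\le0$, we define
$$\|F\|_{b,t}:=\sup_{0<\mu\le1}\mu^b\|P_\mu*F\|_t.$$
This is a Hölder–Besov norm of order $\sigma-b$ for $v=G*F$.

**Lemma 2.1.** *Let $b>0$ with $b\notin\{\sigma-1,\sigma\}$. Put $w_i:=(b-\sigma+\langle i\rangle)_+$ and $v_\mu:=P_\mu*G*F$. For $0\le t'\le t\le T$, $\mu,\mu_0\in(0,1]$ and $\kappa\in(0,b]$ we have*

1. $\|\partial^k\nabla_iv_\mu\|_t\lesssim\mu^{-w_i-|k|}\|F\|_{b,t}$,
2. $\|F\|_{b,t}\le\max\big\{\mu_0^\kappa\|F\|_{b-\kappa,t},\ \|F\|_{b,t'}+C(\mu_0)\int_{t'}^t\|F\|_{b,t''}\,dt''\big\}$.

*Proof.* Writing $P_\nu=p_{\nu^\sigma/2}*p_{\nu^\sigma/2}$ gives $\|\partial^kP_\nu*F\|_t\lesssim\nu^{-b-|k|}\|F\|_{b,t}$. For the first claim, insert this into
$$v_\mu=G*P_1*F+\int_\mu^1\dot G_\nu*F\,\frac{d\nu}\nu.$$
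In the second claim, the scales $\mu\le\mu_0$ give the first term. For $\mu>\mu_0$ we integrate the bound on $\partial_tP_\mu*F$ in time. ∎

Convergence of $F$ in $\|\cdot\|_{b,t}$ implies uniform convergence of $v=G*F$ if $b<\sigma$. In general it implies convergence as distributions before time $t$. Indeed, for a test function $\psi$ supported there, $(L^*)^n\psi$ is integrable and vanishes after time $t$. Hence all derivatives of $q\mapsto\langle p_q*v,\psi\rangle$ are $\lesssim q^{-w_0/\sigma}\|F\|_{b,t}$ on $(0,1]$, and Taylor's formula at $q=1$ bounds $\langle v,\psi\rangle$. So $G*F$ makes sense for $F$ in the completion under $\|\cdot\|_{b,t}$.

As in [7], we also test against exponential kernels. Let $K_\mu$ be the probability density on $\mathbb Y$ which inverts
$$\mathcal D_\mu:=(1+\mu^s\partial_t)\prod_{i=1}^d(1+\mu\partial_{x_i}),$$
and let $K^r_\mu$ be its $r$-th convolution power. The identity $\frac{1+cX}{1+X}=c+\frac{1-c}{1+X}$ shows that, for $\lambda\le1$,
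$$
K^r_\mu=J_{\lambda,\mu}*K^r_{\lambda\mu}. \tag{2.3}
$$
Here $J_{\lambda,\mu}$ is the $\mu$-dilate of a probability measure on $\mathbb Y$ with exponential tails, uniformly in $\lambda$.

For a smooth function $\varphi$ we put
$$
|\varphi|_{\mu,r}(z):=\max_{k_0,\dots,k_d\le r}\ \sup_{y\in\mathbb Y,\ \|y\|\le1}\mu^{|k|}|\partial^k\varphi(z-\mu y)|.
$$
This quantity increases with $\mu$. Writing $a=\mathcal D_\mu^r(K^r_\mu*a)$ and integrating by parts, we obtain
$$
|K^r_\mu*(\varphi a)|\lesssim\tilde K_\mu*\big(|\varphi|_{\mu,r}\,|K_\mu^r*a|\big), \tag{2.4}
$$
$$
|\nabla_i\dot G_\mu*a|_{\mu,r}(z)\lesssim\mu^{\sigma-\langle i\rangle}\int|K^r_\mu*a|(z-\mu y)\,\varpi(y)\,dy. \tag{2.5}
$$
Here $\tilde K_\mu:=\sum_{k_0,\dots,k_d\le r}\mu^{|k|}|\partial^kK^r_\mu|$ is the $\mu$-dilate of a finite measure on $\mathbb Y$ with exponential tails.

We will deal with families $(V_\mu)_{\mu\in(0,1]}$ of $m$-linear operators. Their arguments are smooth functions which are bounded together with all derivatives, except that one argument and its derivatives may grow linearly in $x$. For $m=0$ we mean a family of functions.

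**Definition 2.2.** Let $\theta\in(0,\sigma)$ and let $E=(e_1,\dots,e_n)$ be a list of non-negative functions, called *envelopes*. We write $V=O(A\mu^\rho;E)$ if there are $r\in\mathbb N$ and a finite measure $\pi$ on $\mathbb Y^{m+n}$ with $\int\|y\|^\theta\pi(dy)<\infty$, where $\|y\|:=\max_j\|y_j\|$, such that
$$
|K^r_\mu*V_\mu[\varphi_1,\dots,\varphi_m]|(z)\le A\mu^\rho\int\prod_{j=1}^m|\varphi_j|_{\mu,r}(z-\mu y_j)\prod_{l=1}^ne_l(z-\mu y_{m+l})\,\pi(dy) \tag{2.6}
$$
for all $\mu$, $z$ and $\varphi_1,\dots,\varphi_m$. An empty list $E$ is omitted.

The pair $(r,\pi)$ is always deterministic and independent of $A$, $E$ and the mollification. In each lemma below, the resulting pair is computed from the given pairs, and the resulting $r$ depends only on the given values of $r$. One may always increase $r$. The right-hand side of (2.6) only involves the past of $z$.

**Lemma 2.3.**

1. *If $a=O(A\mu^\rho;E)$ is a family of functions, then $\varphi\mapsto a_\mu\prod_j\varphi_j$ is $O(A\mu^\rho;E)$.*
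2. *If $V=O(A\mu^\rho;E)$ and $V'=O(A'\mu^{\rho'};E')$, then*
$$(\varphi,\psi)\mapsto V_\mu\big[\varphi_1,\dots,\varphi_j\,\nabla_i\dot G_\mu*V'_\mu[\psi],\dots,\varphi_m\big]$$
*is $O(AA'\mu^{\rho+\rho'+\sigma-\langle i\rangle};E,E')$.*
3. *If $W=O(A\mu^\rho;E)$ with $\rho>0$, then $\int_0^\mu W_\nu\frac{d\nu}\nu=O(A\mu^\rho;E)$.*

*Proof.* The first claim follows from (2.4), and the second from (2.5) and the Leibniz rule. In both cases the new measure is the image of a product of measures with finite $\theta$-moments under addition of coordinates.

For the third claim write $\nu=\lambda\mu$, and use (2.3) and $|\varphi|_{\nu,r}\le|\varphi|_{\mu,r}$. Then $K_\mu^r*W_\nu$ satisfies (2.6) with a measure $\lambda^\rho\pi_\lambda$, where the mass and the $\theta$-moment of $\pi_\lambda$ are bounded uniformly in $\lambda$. Now integrate against $d\lambda/\lambda$. ∎

## 3 Existence and stability results for equations with memory

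Let $\delta>0$, put $b:=\beta+\delta$, and let $w_i$ be as in Lemma 2.1. We denote the arguments of $\Upsilon\in\mathcal P$ by $(\zeta_0,\dots,\zeta_d)$ and give $\zeta_i$ the weight $w_i$. The largest weight of a monomial in $\Upsilon$ is denoted by $[\Upsilon]$. Note that $[\partial_i\Upsilon]\le[\Upsilon]-w_i$ whenever $\partial_i\Upsilon\not\equiv0$.

We fix $\delta$ so small that $b\notin\{\sigma-1,\sigma\}$ and $[f]\le b-2\delta$. We also require $b<\sigma$ if $\beta<\sigma$, and $[f]<\sigma$ if the second alternative in (C) holds. Then $[g]=0$.

Throughout this section $\xi$ is a smooth periodic function. The point is to obtain estimates which do not depend on its smoothness.

### 3.1 Regular noise

Let $\mathcal C\in\mathcal P$ with $[\mathcal C]<b$. Equation (1.2) with $f+\mathcal C$ in place of $f$ is understood in the mild form
$$
u=u_0+G*F,\qquad F=\mathbf 1_+\big((f+\mathcal C)(u,\nabla u)+g(u)\xi-(-\Delta)^{\sigma/2}u_0\big). \tag{3.1}
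$$

**Proposition 3.1.** *Equation (3.1) has a unique maximal solution $u\in C([0,T_{\max}),C^1(\mathbb T^d))$, and all its spatial derivatives are continuous. The function $t\mapsto\|F\|_{b,t}$ is continuous and vanishes at $0$. If $T_{\max}<\infty$, it tends to infinity as $t\uparrow T_{\max}$.*

*Proof.* By (2.2), Picard iteration gives a unique solution, which can be continued as long as its $C^1$-norm stays bounded. Higher spatial derivatives are controlled successively by applying the singular Gronwall inequality to difference quotients. Continuity of the norm follows from Lemma 2.1(2) with $\kappa=b$.

Suppose that $\|F\|_{b,t}\le M$. Put $\Lambda:=1+\|F\|_t$ and $\mu:=\Lambda^{-1/b}$. Then
$$\|\nabla_i(G*F-v_\mu)\|_t\lesssim\mu^{\sigma-\langle i\rangle}\Lambda\le\mu^{-w_i},$$
so Lemma 2.1(1) gives $\|\nabla_iu\|_t\lesssim_M\Lambda^{w_i/b}$. By (3.1),
$$\Lambda\le C(M,\xi,\mathcal C)\,\Lambda^{\max([f],[\mathcal C])/b}.$$
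The exponent is less than one. Hence $\Lambda$ is bounded, and so is the $C^1$-norm of $u$. ∎

We set $\|F\|_{b,t}:=\infty$ for $t\ge T_{\max}$.

### 3.2 Singular noise

We want to express $F$ through the coarse field $U_\mu:=u_0+v_\mu$, in the form $F=\Phi_\mu[U_\mu]+R_\mu$ with a bounded remainder. Since $\mu\partial_\mu U_\mu=-\dot G_\mu*F$, the functional $\Phi_\mu$ should approximately solve the flow equation
$$\mu\partial_\mu\Phi_\mu=D\Phi_\mu(\dot G_\mu*\Phi_\mu).$$
The terms generated by iterating this equation are indexed as follows.

A *symbol* $\tau$ has a degree $|\tau|$, an order $o(\tau)$, a number of noises $n(\tau)$ and a list $\Upsilon^\tau$ of non-zero elements of $\mathcal P$. There are two *basic* symbols:

* $\circ$ has degree $-\beta$, order $1$, one noise and the list $(g)$;
* $\bullet$ has degree $0$, order $2$, no noise and the list $(f)$.

Whenever $\tau_1,\tau_2$ are symbols and $\partial_i\Upsilon_j^{\tau_1}\not\equiv0$ for some $j$ and $0\le i\le d$, we form a new symbol $\tau=(\tau_1,j,i,\tau_2)$. Its list is the concatenation of the two lists, with $\Upsilon_j^{\tau_1}$ replaced by $\partial_i\Upsilon_j^{\tau_1}$. The orders and the numbers of noises are added, and
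$$|\tau|:=|\tau_1|+|\tau_2|+\sigma-\langle i\rangle.$$
Symbols built in different ways are regarded as different, so no symmetry factors occur. We put $[\tau]:=\sum_j[\Upsilon^\tau_j]$, and we call $\tau$ *inert* if all $\Upsilon^\tau_j$ are constant.

**Lemma 3.2.**

1. *We have $|\tau|-[\tau]\ge-b+\delta o(\tau)$. In particular, $|\tau|\ge-\beta+\delta$ if $\tau$ is not basic.*
2. *If $\tau$ is not inert, then $|\tau|>-\sigma$. If some $\Upsilon^\tau_j$ depends on $\nabla u$, then $|\tau|>-1$.*
3. *If $g$ is constant and $\tau\ne\circ$, then $|\tau|\ge-[f]$.*
4. *If $\tau$ is not basic and $|\tau|\le-\sigma$, then $\tau$ is inert and $n(\tau)$ is odd.*

*Proof.* Since $w_i+\sigma-\langle i\rangle\ge b$, we have
$$|\tau|-[\tau]\ge(|\tau_1|-[\tau_1])+(|\tau_2|-[\tau_2])+b.$$
This gives (1) by induction. If $g$ is constant, then $\tau_1\neq\circ$, so it also gives $|\tau|-[\tau]\ge-[f]$ and hence (3). Claim (2) follows from (1), because $[\tau]\ge w_0$ in the first case and $[\tau]\ge w_1$ in the second.

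In the situation of (4), $\tau$ is inert by (2) and $\beta>\sigma$ by (1). So $g$ is constant, and $f$ is odd by (3) and (C). By induction, every $\Upsilon^\tau_j$ is even or odd, and their product has parity $(-1)^{n(\tau)+1}$. This product is a non-zero constant, so $n(\tau)$ is odd. ∎

Fix an integer $N\ge2$ with $\delta N\ge b+\delta$. There are finitely many symbols of order at most $N$, and they include all symbols with $|\tau|\le0$.

For non-basic $\tau$ let real constants $c^\tau$ and $c^\tau_{j,i}$, $1\le i\le d$, be given. We require that $c^\tau=0$ if $|\tau|>0$, and that $c^\tau_{j,i}=0$ if $|\tau|>-1$ or $\tau$ is inert. We define operators with one argument for each entry of $\Upsilon^\tau$, starting from
$$V^\bullet_\mu[\varphi]:=\mathbf 1_+\varphi,\qquad V^\circ_\mu[\varphi]:=\mathbf 1_+\xi\varphi.$$
For $\tau=(\tau_1,j,i,\tau_2)$ we put
$$
W^\tau_\mu[\varphi,\psi]:=V^{\tau_1}_\mu\big[\varphi_1,\dots,\varphi_j\,\nabla_i\dot G_\mu*V_\mu^{\tau_2}[\psi],\dots\big]. \tag{3.2}
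$$
If $\tau$ is inert, we replace this operator by $W_\mu^\tau[1,\dots,1]$ times the product of the arguments. This does not change its values on constants. Finally,
$$
V^\tau_\mu[\varphi]:=\mathbf 1_+\Big(c^\tau\prod_l\varphi_l+\sum_{j,i}c^\tau_{j,i}\nabla_i\varphi_j\prod_{l\ne j}\varphi_l\Big)+\int_0^\mu W^\tau_\nu[\varphi]\frac{d\nu}\nu. \tag{3.3}
$$

As $\xi$ is smooth, all these operators act continuously on functions whose spatial derivatives of every order are bounded. In this topology $W_\nu^\tau$ is of size $\nu^\sigma$, because $\nabla_i$ can be moved off $\dot G_\nu$. So the integral in (3.3) converges. Since $\sigma>1$, one argument may also grow linearly in $x$.

**Definition 3.3.** The family $(V^\tau)_{o(\tau)\le N}$ is called an *enhanced noise*. Given a pair $(r,\pi)$ for each $\tau$, it has *size* at most $A$ if $V^\tau=O(A\mu^{|\tau|-\delta/2})$ for all these $\tau$. Two enhanced noises have *distance* at most $A'$ if their differences satisfy the same bounds with $A'$ in place of $A$.

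We define
$$\Phi^\tau_\mu[U]:=V^\tau_\mu\big[(\Upsilon_j^\tau(U,\nabla U))_j\big],\qquad\Phi_\mu:=\sum_{o(\tau)\le N}\Phi_\mu^\tau.$$
By Lemma 3.2(2), $\Phi_0[u]=\mathbf 1_+\big((f+\mathcal C)(u,\nabla u)+g(u)\xi\big)$ with the counterterm
$$
\mathcal C(\zeta):=\sum_{\tau\text{ not basic}}\Big(c^\tau\prod_l\Upsilon^\tau_l+\sum_{j,i}c^\tau_{j,i}\,\zeta_i\,\partial_0\Upsilon^\tau_j\prod_{l\ne j}\Upsilon^\tau_l\Big). \tag{3.4}
$$
Lemma 3.2(1) and $w_1\le w_0+1$ show that $[\mathcal C]<b$. By the solution driven by the enhanced noise we mean the solution of (3.1) with this $\mathcal C$.

**Theorem 3.4.** *Fix $T$, $u_0$ and the pairs $(r,\pi)$. For all $A,M\ge1$ there are $t_*,\eta,C>0$ such that the following holds for enhanced noises of size at most $A$. Suppose that $\|F\|_{b,t}\le M$ for some $t\in[0,T]$.*

1. *We have $\|F\|_{b,(t+t_*)\wedge T}\le M+1$.*
2. *If $\tilde F$ belongs to a second enhanced noise at distance at most $A'\le\eta$, then $\tilde F$ exists up to time $t$ and $\|F-\tilde F\|_{b,t}\le CA'$.*

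### 3.3 Proof of Theorem 3.4

The main step is a gain of regularity.

**Proposition 3.5.** *Let $t\le T$, and consider two enhanced noises of size at most $A$ and distance at most $A'$. If $\|F\|_{b,t},\|\tilde F\|_{b,t}\le M$, then, with $C=C(A,M)$,*
$$\|F\|_{b-\delta/2,t}\le C,\qquad\|F-\tilde F\|_{b-\delta/2,t}\le C\big(\|F-\tilde F\|_{b,t}+A'\big).$$

*Proof.* All bounds are causal, so we may extend $F$ and $\tilde F$ by zero after time $t$. Take a common $r$ and put $\|a\|_{(\mu)}:=\|K^r_\mu*a\|_t$. This is non-increasing in $\mu$ by (2.3), and $\|P_\mu*a\|_t\lesssim\|a\|_{(\mu)}$ by (2.5).

The Leibniz rule, (3.2) and (3.3) give
$$
\mu\partial_\mu\Phi_\mu=D\Phi_\mu(\dot G_\mu*\Phi_\mu)-H_\mu,\qquad H_\mu:=\sum_{\substack{o(\tau_1),\,o(\tau_2)\le N\\ o(\tau_1)+o(\tau_2)>N}}D\Phi^{\tau_1}_\mu(\dot G_\mu*\Phi^{\tau_2}_\mu).
$$
Hence, up to time $t$, the remainder $R_\mu:=F-\Phi_\mu[U_\mu]$ solves the linear equation
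$$
R_\mu=-\mathbf 1_+(-\Delta)^{\sigma/2}u_0+\int_0^\mu\Big(D\Phi_\nu[U_\nu](\dot G_\nu*R_\nu)+H_\nu[U_\nu]\Big)\frac{d\nu}\nu. \tag{3.5}
$$
Here we used that $U_\mu\to u$ uniformly, together with all spatial derivatives, as $\mu\to0$. For the same reason $\|R_\mu\|_t$ is bounded in $\mu$.

By Lemma 2.1(1) and the chain rule, $|\Upsilon(U_\mu,\nabla U_\mu)|_{\mu,r}\le C\mu^{-[\Upsilon]}$ for each $\Upsilon\in\mathcal P$. Together with (2.5), (2.6) and Lemma 3.2(1), this yields
$$
\|\Phi^\tau_\mu[U_\mu]\|_{(\mu)}\le C\mu^{-b+\delta o(\tau)-\delta/2},\qquad
\|D\Phi^\tau_\mu[U_\mu](\dot G_\mu*a)\|_{(\mu)}\le C\mu^{\delta o(\tau)-\delta/2}\|a\|_{(\mu)}. \tag{3.6}
$$
By the choice of $N$ we get $\|H_\mu[U_\mu]\|_{(\mu)}\le C\mu^{\delta/2}$. Therefore
$$\|R_\mu\|_{(\mu)}\le C+C\int_0^\mu\nu^{\delta/2}\|R_\nu\|_{(\nu)}\frac{d\nu}\nu.$$
Gronwall's inequality gives $\|R_\mu\|_{(\mu)}\le C$, and so $\|F\|_{(\mu)}\le C\mu^{-b+\delta/2}$. This is the first claim.

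For the second claim put $\Theta:=\|F-\tilde F\|_{b,t}+A'$. Lemma 2.1(1) gives
$$|\Upsilon(U_\mu,\nabla U_\mu)-\Upsilon(\tilde U_\mu,\nabla\tilde U_\mu)|_{\mu,r}\le C\Theta\mu^{-[\Upsilon]}.$$
By multilinearity, the differences of the terms in (3.6) satisfy (3.6) with an additional factor $\Theta$. Subtracting the two equations (3.5) and applying Gronwall's inequality, we obtain $\|R_\mu-\tilde R_\mu\|_{(\mu)}\le C\Theta$. ∎

*Proof of Theorem 3.4.* (1) Let $t'\in[t,T]$ satisfy $\|F\|_{b,t'}\le M+1$. Lemma 2.1(2) and Proposition 3.5 give
$$\|F\|_{b,t'}\le\max\big\{C\mu_0^{\delta/2},\ M+C(\mu_0)(M+1)(t'-t)\big\}.$$
Choose $\mu_0$ and then $t_*$ such that this is at most $M+1/2$ for $t'\le t+t_*$. The claim follows from Proposition 3.1 by continuity.

(2) Put $\Theta(t'):=\|F-\tilde F\|_{b,t'}$. As long as $t'\le t$ and $\|\tilde F\|_{b,t'}\le M+1$, the same two results give, for small $\mu_0$,
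$$\Theta(t')\le\max\Big\{\tfrac12\big(\Theta(t')+A'\big),\ C\int_0^{t'}\Theta(t'')\,dt''\Big\}.$$
Hence $\Theta(t')\le CA'$. If $C\eta\le1/2$, then Proposition 3.1 shows that this bound persists up to time $t$. ∎

### 3.4 Global solutions

We now take $g=1$ and consider two cases:

**(Φ)** $f=-u^m$ with $m\ge3$ odd, and $\beta\ge\sigma$;

**(K)** $f=|\nabla u|^2$, $\sigma=2$ and $\beta\ge1$.

The lower bounds on $\beta$ are no restriction, since (A) remains true if $\beta$ is increased.

**Theorem 3.6.** *In the cases (Φ) and (K), every solution driven by an enhanced noise of size at most $A$ exists on $[0,T]$ and satisfies $\|F\|_{b,T}\le C(A,T,u_0)$.*

Put $\mathsf Du:=u$ and $\iota:=0$ in case (Φ). Put $\mathsf Du:=\nabla u$, $\iota:=1$ and $m:=2$ in case (K). Let
$$w:=b-\sigma+\iota>0,\qquad\gamma:=\frac{\sigma-\iota}{m-1},\qquad b_c:=m\gamma=\gamma+\sigma-\iota.$$
From $[f]=mw<b$ we get $w<\gamma$ and $b<b_c$. Fix $t\le T$ with $t<T_{\max}$, and define
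$$Z(\bar\mu):=\bar\mu^{\gamma}\sup_{\mu\le\bar\mu}(\mu/\bar\mu)^w\|\mathsf Dv_\mu\|_t.$$
This function is continuous and $Z(0+)=0$.

**Lemma 3.7.** *For every $\eta\in(0,1)$ there is $\mu_0=\mu_0(\eta,A,u_0)>0$ with the following property. If $\bar\mu\le\mu_0$ and $Z(\bar\mu)\le\eta$, then*
$$\|P_\mu*F\|_t\le C\eta^m\bar\mu^{-b_c}(\bar\mu/\mu)^b\quad\text{for }\mu\le\bar\mu, \tag{3.7}$$
$$\|P_{\bar\mu}*(F-f(\mathsf Dv_{\bar\mu}))\|_t\le C\eta^{2m-1}\bar\mu^{-b_c}, \tag{3.8}$$
$$Z(\bar\mu)\le\bar\mu^\gamma\|\mathsf Dv_{\bar\mu}\|_t+C\eta^m. \tag{3.9}$$
*The constant $C$ does not depend on $\eta$, $\bar\mu$, $A$, $u_0$ or $t$.*

*Proof.* Choose $\mu_0\le1$ such that $A\mu_0^{\delta/2}\le\eta^{2m-1}$ and $\mu_0^\gamma\|u_0\|_{C^n}\le\eta^{2m-1}$ for a sufficiently large fixed $n$. By the semigroup property,
$$|\mathsf DU_\mu|_{\mu,r}\lesssim\eta\bar\mu^{-\gamma}(\bar\mu/\mu)^w\quad\text{for }\mu\le\bar\mu.$$

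The entries of $\Upsilon^\tau$ are homogeneous polynomials in $\mathsf Du$. If $l$ is the sum of their degrees, then $[\tau]=wl$, and induction gives
$$|\tau|-\gamma l=-b_c+n(\tau)(b_c-\beta). \tag{3.10}$$
We repeat the derivation of (3.6), distinguishing two cases.

* If $n(\tau)\ge1$, then (3.10) and $b_c-\beta>\delta$ produce a factor $A\bar\mu^{\delta/2}\le\eta^{2m-1}$.
* If $n(\tau)=0$, then no counterterms are involved, and Lemma 2.3 gives $V^\tau=O(\mu^{|\tau|})$ independently of $A$. Here $l=m$ for $\tau=\bullet$, and $l\ge2m-1$ otherwise.

With $l_\bullet:=m$ and $l_\tau:=2m-1$ for $\tau\ne\bullet$, we obtain
$$
\|\Phi^\tau_\mu[U_\mu]\|_{(\mu)}\lesssim\eta^{l_\tau}\bar\mu^{-b_c}(\mu/\bar\mu)^{-b+\delta o(\tau)-\delta/2},
$$
$$
\|D\Phi^\tau_\mu[U_\mu](\dot G_\mu*a)\|_{(\mu)}\lesssim\eta^{m-1}(\mu/\bar\mu)^{\delta o(\tau)-\delta/2}\|a\|_{(\mu)}.
$$
Now (3.5) and Gronwall's inequality give $\|R_\mu\|_{(\mu)}\lesssim\eta^{2m-1}\bar\mu^{-b_c}$, which proves (3.7). It also proves (3.8), because $\Phi_{\bar\mu}^\bullet[U_{\bar\mu}]=f(\mathsf Dv_{\bar\mu}+\mathbf 1_+\mathsf Du_0)$. Integrating (3.7) over the scales gives
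$$\|\mathsf D(v_\mu-v_{\bar\mu})\|_t\lesssim\eta^m\bar\mu^{-\gamma}(\bar\mu/\mu)^w,$$
and hence (3.9). ∎

**Lemma 3.8.** *In case (K) we have $\|u-u_0\|_t\le M$, where $M$ only depends on $A$, $T$ and $u_0$.*

*Proof.* For $\mu_1\le1$, replace $G$ in (3.1) by $\int_0^{\mu_1}\dot G_\nu\frac{d\nu}\nu=G-G*P_{\mu_1}$, and denote the solution by $(\hat u,\hat F)$. Lemma 2.1 and Propositions 3.1 and 3.5 hold with the same proofs if we use $\int_\mu^{\mu_1}\dot G_\nu*\hat F\,\frac{d\nu}\nu$ in place of $v_\mu$ and restrict the norms to $\mu\le\mu_1$. The constants in Lemma 2.1(1) and Proposition 3.5 do not depend on $\mu_1$.

So, as long as the restricted norm of $\hat F$ is at most $1$, it is at most $C(A)\mu_1^{\delta/2}$. Fix $\mu_1$ such that the latter is at most $1/2$. Then $\hat u$ exists on $[0,T]$ and $\|P_{\mu_1}*\hat F\|_T\le\mu_1^{-b}$. Since $b<2$, we also have $\|\hat u-u_0\|_T\lesssim1$.

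The function $f+\mathcal C$ depends on $\nabla u$ only. Hence
$$Y:=\pm(u-\hat u)-(\mu_1^{-b}+1)\,G*\mathbf 1_+$$
is of the form $G*S$, where $S$ is bounded and $S\le\mathbf 1_+(B\cdot\nabla Y-1)$ for a bounded vector field $B$. Suppose that $Y$ has a positive maximum over $[0,t]\times\mathbb T^d$ at $z$. Then $\nabla Y(z)=0$, so $S\le-1/2$ near $z$. For small $q$ this gives
$$0\le Y(z)-p_q*Y(z)=\int_0^qp_{q'}*S(z)\,dq'<0,$$
a contradiction. Thus $Y\le0$ for both signs. ∎

*Proof of Theorem 3.6.* We claim that, for small $\eta=\eta(A,T,u_0)$, there is no $\bar\mu\le\mu_0$ with $Z(\bar\mu)=\eta$. Given the claim, $Z(\mu_0)<\eta$ by continuity. Since $\|P_\mu*F\|_t$ is non-increasing in $\mu$, (3.7) then bounds $\|F\|_{b,t}$ independently of $t$. The theorem follows from Proposition 3.1.

Suppose that $Z(\bar\mu)=\eta$ and put $X:=\|\mathsf Dv_{\bar\mu}\|_t$. For small $\eta$, (3.9) gives $\eta/2\le\bar\mu^\gamma X\le\eta$. Recall that $Lv_{\bar\mu}=P_{\bar\mu}*F$.

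*Case (Φ).* By symmetry of the argument we may assume that $v_{\bar\mu}(z)=X$ at some point $z$. At this maximum, $P_{\bar\mu}*F(z)\ge0$. Moreover, by (3.7),
$$P_{\bar\mu}*(X-v_{\bar\mu})(z)=\int_0^{\bar\mu^\sigma}p_q*P_{\bar\mu}*F(z)\,dq\lesssim\eta^m\bar\mu^{-\gamma}.$$
Since $X^m-v_{\bar\mu}^m\le mX^{m-1}(X-v_{\bar\mu})$, estimate (3.8) yields
$$0\le P_{\bar\mu}*F(z)\le-X^m+C\eta^{2m-1}\bar\mu^{-b_c}.$$
Thus $(\eta/2)^m\le C\eta^{2m-1}$, which is false for small $\eta$.

*Case (K).* Put $Y(t',x):=v_{\bar\mu}(X^{-s}t',X^{-1}x)$ for $t'\le X^st$. By Lemma 3.8 and (3.8),
$$\|Y\|_\infty\le M,\qquad\|\nabla Y\|_\infty=1,\qquad\big\|LY-P_{\bar\mu X}*|\nabla Y|^2\big\|_\infty\le4C\eta.$$
As $\bar\mu X\le\eta$, this contradicts Lemma A.2 for small $\eta$. ∎

## 4 The enhanced noise

It remains to choose the constants in (3.3) such that the enhanced noises built from mollifications of $\xi$ converge. For $|\tau|\le0$, Lemma 2.3(3) does not apply to the integral in (3.3). We first isolate its divergent part.

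### 4.1 Localisation

The *local coefficients* of a multilinear operator $W$, of order $0$ and $1$ respectively, are the functions
$$\ell^0:=W[1,\dots,1],\qquad\ell^{j,i}:=W[1,\dots,x_i,\dots,1]-x_i\ell^0,$$
where $x_i$ stands in the $j$-th argument. The operator
$$W^\perp[\varphi]:=W[\varphi]-\ell^0\prod_l\varphi_l-\sum_{j,i}\ell^{j,i}\,\nabla_i\varphi_j\prod_{l\ne j}\varphi_l$$
vanishes if one argument is an affine function of $x$ and the others are constant.

The next lemma freezes slowly varying arguments at the cost of one moment condition. A first-order estimate of this kind for Volterra kernels is [21, Lemma 3.4]. For our induction it is essential that the conclusion retains the full moment $\theta$.

**Lemma 4.1.** *Let $\theta\in(1,\sigma)$ and $W=O(A\mu^\rho;E)$.*

1. *A local coefficient of order $k\in\{0,1\}$ is $O(A\mu^{\rho+k};E)$, with $\theta-k$ in place of $\theta$.*
2. *If $E$ is empty and $\rho>-\theta$, then $\int_0^\mu W^\perp_\nu\frac{d\nu}\nu=O(A\mu^\rho)$.*

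*Proof.* (1) The case $k=0$ is immediate. For $k=1$ fix $z=(t,x)$ and put $X(t',x'):=x'_i-x_i$. Then
$$\ell^{j,i}=W[1,\dots,X,\dots,1]-X\ell^0,\qquad|X|_{\mu,r}(z-\mu y)\lesssim\mu(1+\|y\|).$$
Now apply (2.6) and (2.4) at $z$.

(2) By (1) and Lemma 2.3(1), we have $W^\perp=O(A\mu^\rho)$, say with the pair $(r,\pi)$ and $r\ge2$. Fix $z=(t,x)$ and $\nu=\lambda\mu\le\mu$. Put
$$\varphi_j':=\varphi_j-\varphi_j(z),\qquad\varphi_j'':=\varphi'_j-\nabla\varphi_j(z)\cdot(\,\cdot-x).$$
For $y\in\mathbb Y^m$ write
$$Q:=\lambda(1+\|y\|),\qquad N_j:=|\varphi_j|_{\mu,r}(z),\qquad N_j':=|\varphi_j|_{\mu,r}(z-\nu y_j).$$
We use Taylor's formula if $Q\le1$ and the triangle inequality if $Q>1$. Since $\sigma\le\min(s,2)$, this gives
$$
|\varphi_j'|_{\nu,r}(z-\nu y_j)\lesssim(Q\wedge1)(N_j+N_j'),
$$
$$
|\varphi_j''|_{\nu,r}(z-\nu y_j)\lesssim(Q\wedge1)^\sigma(N_j+N_j')+Q\mathbf 1_{Q>1}N_j.
$$

Expand $W_\nu^\perp[\varphi]$ using $\varphi_j=\varphi_j(z)+\varphi_j'$. The term without any factor $\varphi'_j$ vanishes. In a term with exactly one such factor, we may replace it by $\varphi_j''$. Now apply (2.6) at the scale $\nu$ and the point $z$. The integrand is bounded by terms of two kinds:

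* $(Q\wedge1)^\sigma$ times a product with one factor $N_j$ or $N_j'$ for each $j$;
* $Q\mathbf 1_{Q>1}\prod_jN_j$.

In units of $\mu$, the factors of the first kind are evaluated within distance $Q$ of $z$. Those of the second kind are evaluated at $z$ itself. Moreover,
$$(Q\wedge1)^\sigma(1+Q)^\theta+Q\mathbf 1_{Q>1}\lesssim Q^\theta.$$
Using also (2.3), we see that $K_\mu^r*W^\perp_\nu$ satisfies (2.6) at the scale $\mu$ with a measure $\lambda^\rho\pi_\lambda$ such that $\int(1+\|y\|)^\theta\pi_\lambda(dy)\lesssim\lambda^\theta$. Since $\rho+\theta>0$, we can integrate against $d\lambda/\lambda$. ∎

The second lemma will control the influence of the starting time.

**Lemma 4.2.** *Let $\theta\in(0,\sigma)$ and $\rho>-\theta$. Let $V_\mu=V_0+\int_0^\mu W_\nu\frac{d\nu}\nu$, where the values of $V_0$ vanish for $t>0$. If $V=O(A\mu^\rho)$ and $W=O(A\mu^\rho;\mathbf 1_-)$, then $V=O(A\mu^\rho;\mathbf 1_-)$.*

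*Proof.* Let $\psi$ be smooth, equal to $0$ on $(-\infty,1]$ and equal to $1$ on $[2,\infty)$. Put $\psi_\mu(t):=\psi(t/\mu^s)$. We have $|1-\psi_\mu|_{\mu,r}(z)\lesssim\mathbf 1_-(z-\mu(3,0))$. So (2.4) and the bound on $V$ give the claim for $(1-\psi_\mu)V_\mu$.

Next, $\psi_\mu V_\mu=\int_0^\mu\psi_\mu W_\nu\frac{d\nu}\nu$, and $|\psi_\mu|_{\nu,r}\lesssim\mathbf 1_{t\ge\mu^s}$ for $\nu=\lambda\mu\le\mu$. At points with $t\ge\mu^s$, the envelope in the bound on $W_\nu$ vanishes unless $\lambda\|y\|\ge1$. After applying (2.4), we may therefore restrict $\pi$ to this set. Since
$$\int_{\lambda\|y\|\ge1}(1+\lambda\|y\|)^\theta\,\pi(dy)\lesssim\lambda^\theta,$$
we conclude as in the proof of Lemma 4.1(2). ∎

### 4.2 Stochastic construction of the enhanced noise

Let $\xi$ satisfy (A), and let $\chi\in C_c^\infty(\mathbb R^{1+d})$ have integral one. For $\varepsilon\in(0,1]$ put $\chi_\varepsilon(\varepsilon y):=\varepsilon^{-D}\chi(y)$ and $\xi_\varepsilon:=\chi_\varepsilon*\xi$.

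In this subsection $h$ ranges over the unit ball of the Cameron–Martin space of $\xi$. We write $h_\varepsilon:=\chi_\varepsilon*h$, and $D_h$ denotes the derivative in the direction $h$. We use the Gaussian Poincaré inequality [19, Section 1.5]: for continuous polynomial functionals $Y$ of $\xi_\varepsilon$ and $2\le p<\infty$,
$$\|Y-\mathbb EY\|_{L^p}\lesssim_p\big\|\sup_h|D_hY|\big\|_{L^p}. \tag{4.1}$$

Since $|h(\psi)|\le\|\xi(\psi)\|_{L^2}$, assumption (A) shows that $h$ is a measure with total variation $\lesssim\mu^{D-\beta}$ on each box of scale $\mu\le1$. The same holds for $h_\varepsilon$, uniformly in $\varepsilon$. Put
$$\omega_\mu(t,x):=(1+t_+^{1/s}/\mu)^{-\theta}.$$
Then $\mathbf 1_-(z-\mu y)\le(1+\|y\|)^\theta\omega_\mu(z)$ for $y\in\mathbb Y$. By the exponential decay of $K_\mu$, we get
$$
K_\mu*|h_\varepsilon|\lesssim\mu^{-\beta},\qquad K_\mu*\big(|h_\varepsilon|(\cdot-y')\,\mathbf 1_-(\cdot-\mu y)\big)\lesssim\mu^{-\beta}(1+\|y\|)^\theta\omega_\mu \tag{4.2}
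$$
for all $y,y'\in\mathbb Y$. In the other direction,
$$\omega_\mu(z)\lesssim\int_0^\infty\mathbf 1_-(z-\mu(t',0))\,(1+t')^{-1-\theta/s}\,dt'. \tag{4.3}$$
Thus a bound by $\omega_\mu$ gives a bound with the envelope $\mathbf 1_-$ for every moment below $\theta$.

**Theorem 4.3.** *There are deterministic constants $c^\tau_\varepsilon$ and $c^\tau_{j,i,\varepsilon}$ such that the operators $V^\tau=V^{\tau,\varepsilon}$ built from $\xi_\varepsilon$ satisfy*
$$V^{\tau,\varepsilon}=O(A_\varepsilon\mu^{|\tau|-\kappa}),\qquad V^{\tau,\varepsilon}-V^{\tau,\varepsilon'}=O(A_{\varepsilon,\varepsilon'}\mu^{|\tau|-\kappa}) \tag{4.4}$$
*for all $T\ge1$, $\kappa>0$ and $\theta<\sigma$. For every $p<\infty$, the random variables $A_\varepsilon$ are bounded in $L^p$, and $A_{\varepsilon,\varepsilon'}\to0$ in $L^p$ as $\varepsilon,\varepsilon'\to0$. The two approximations may use different mollifiers.*

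*Proof.* For $t_0\in[-T,0]$, define $V^{\tau,(t_0)}$ with $\mathbf 1_{t>t_0}$ in place of $\mathbf 1_+$, keeping the same constants. By stationarity it is, in law, a time shift of $V^\tau$. We mark the difference between the objects started at $t_0$ and at $0$ by $\flat$. By induction on $o(\tau)$, we prove (4.4) together with
$$V^{\tau,\flat}=O(A\mu^{|\tau|-\kappa};\mathbf 1_-), \tag{4.5}$$
$$D_hV^\tau=O(A\mu^{|\tau|+\beta-\kappa};|h_\varepsilon|),\qquad D_hV^{\tau,\flat}=O(A\mu^{|\tau|+\beta-\kappa};|h_\varepsilon|,\mathbf 1_-). \tag{4.6}$$
Here $A$ does not depend on $h$, and its moments are bounded uniformly in $\varepsilon$ and $t_0$. The integers $r$ depend only on $\tau$. It suffices to consider small $\kappa$ and $\theta$ close to $\sigma$, and small losses in these two parameters are harmless.

*Step 1: Basic symbols.* For $\bullet$ all claims follow from Lemma 2.3(1), as does (4.6) for $\circ$. By (4.1) and (4.2),
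$$\|K_\mu*(\mathbf 1_+\xi_\varepsilon)(z)\|_{L^p}\lesssim\mu^{-\beta},\qquad\|K_\mu*(\mathbf 1_{t_0<t\le0}\,\xi_\varepsilon)(z)\|_{L^p}\lesssim\mu^{-\beta}\omega_\mu(z).$$
The first variable has variance $\int|\hat\chi_\varepsilon|^2|\hat\psi|^2\,dS$, where $S$ is the spectral measure of $\xi$ and $\psi:=\mathbf 1_+K_\mu(z-\cdot)$. By Fatou's lemma, $\hat\psi\in L^2(S)$. So this variable converges as $\varepsilon\to0$, and the limit does not depend on $\chi$. Now (4.4) and (4.5) follow from Lemma A.1, (2.3), (4.3) and Lemma 2.3(1).

*Step 2: Terms which need no renormalisation.* Let $\tau$ be non-basic. Apply the Leibniz rule for differences and for $D_h$ to (3.2). By Lemma 2.3(1) and (2), $W^\tau$ satisfies all bounds in (4.4)–(4.6).

The counterterms are deterministic and $|\tau|+\beta\ge\delta$. Hence Lemma 2.3(3) proves (4.6) for $V^\tau$. If $|\tau|>0$, it proves (4.4) and (4.5) as well.

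From now on let $|\tau|\le0$ and $\rho:=|\tau|-\kappa$, so that $\rho+\beta>0$. By Lemma 3.2(4), we may assume that one of the following holds:

(I) $\rho-\kappa>-\theta$;

(II) $\tau$ is inert and $n(\tau)$ is odd.

In case (I), Lemma 4.1(2) gives (4.4) for the contribution of $(W^\tau)^\perp$. In case (II) this contribution vanishes, and so do the local coefficients of order $1$.

Let $\ell_\nu$ be a local coefficient of $W^\tau_\nu$ of order $k$. It is periodic and stationary in $x$. Let $c$ be the corresponding constant in (3.3). By Lemma 2.3(1), it remains for (4.4) to bound
$$a_\mu:=c\,\mathbf 1_++\int_0^\mu\ell_\nu\frac{d\nu}\nu$$
with the exponent $\rho+k$, up to a small loss. If $|\tau|+k>0$, then $c=0$, and Lemmas 4.1(1) and 2.3(3) apply. So let $|\tau|+k\le0$. We define
$$\bar\ell_\nu(t):=\mathbb E\,K^r_\nu*\ell_\nu(t,x),\qquad c:=-\int_0^1\bar\ell_\nu(1)\frac{d\nu}\nu. \tag{4.7}$$
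For fixed $\varepsilon$ the integrand is of size $\nu^\sigma$, so $c$ is finite. By causality it does not depend on $T$. We have
$$
a_\mu=\int_0^\mu(\ell_\nu-\mathbb E\ell_\nu)\frac{d\nu}\nu+\int_0^\mu\big(\mathbb E\ell_\nu-\bar\ell_\nu(1)\mathbf 1_+\big)\frac{d\nu}\nu-\mathbf 1_+\int_\mu^1\bar\ell_\nu(1)\frac{d\nu}\nu. \tag{4.8}
$$

*Step 3: The fluctuations.* Write $K^{r+1}_\mu=K_\mu*J_{\nu/\mu,\mu}*K^r_\nu$. By (4.6) for $W^\tau$, Lemma 4.1(1) and (4.2),
$$|D_hK_\mu^{r+1}*\ell_\nu|\lesssim A\nu^{\rho+k+\beta}\mu^{-\beta}.$$
Thus (4.1) gives
$$\|K_\mu^{r+1}*(\ell_\nu-\mathbb E\ell_\nu)(z)\|_{L^p}\lesssim\nu^{\rho+k}(\nu/\mu)^\beta. \tag{4.9}$$
The integral of the right-hand side against $d\nu/\nu$ over $(0,\mu)$ is $\lesssim\mu^{\rho+k}$.

*Step 4: The expectations.* By induction and (4.7), the map $\xi\mapsto-\xi$ multiplies $W^\tau$ and $V^\tau$ by $(-1)^{n(\tau)}$, and the constants vanish if $n(\tau)$ is odd. So in case (II) the last two terms in (4.8) are zero.

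Consider case (I). Lemma 4.1(1) gives $|\bar\ell_\nu|\lesssim\nu^{\rho+k}$. As $\rho+k<0$, the last term in (4.8) is $\lesssim\mu^{\rho+k}$.

For $0<t\le t'\le T$ choose $t_0=t-t'$. Stationarity, (4.5) for $W^\tau$, Lemma 4.1(1) and Markov's inequality for the measure $\pi$ give
$$|\bar\ell_\nu(t')-\bar\ell_\nu(t)|=|\mathbb E\,K^r_\nu*\ell^\flat_\nu(t,x)|\lesssim\nu^{\rho+k}(t^{1/s}/\nu)^{k-\theta}.$$
We use this to compare $\bar\ell_\nu(t)$ with $\bar\ell_\nu(1)$. Since $1-K_\nu^r*\mathbf 1_+$ decays exponentially in $t/\nu^s$, we obtain
$$\big|K^r_\nu*\big(\mathbb E\ell_\nu-\bar\ell_\nu(1)\mathbf 1_+\big)\big|\lesssim\nu^{\rho+\theta}\,t^{(k-\theta)/s}\,\mathbf 1_+.$$
Because $\theta<s$, the convolution of $t^{(k-\theta)/s}\mathbf 1_+$ with $K_\mu$ is $\lesssim\mu^{k-\theta}$. As $\rho+\theta>0$, the middle term in (4.8), convolved with $K^{r+1}_\mu$, is $\lesssim\mu^{\rho+k}$.

*Step 5: Proof of (4.4).* Steps 3 and 4 show that
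$$\|K_\mu^{r+1}*a_\mu(z)\|_{L^p}\lesssim\mu^{\rho+k}$$
uniformly in $\varepsilon$. Now fix $\mu$, $\nu$ and $z$, and consider an integrand in (4.8), convolved with $K_\mu^{r+1}$ and evaluated at $z$. The difference of its values for $\varepsilon$ and $\varepsilon'$ tends to zero in $L^p$, by (4.4) for $W^\tau$. By dominated convergence in $\nu$, the same is true for $K_\mu^{r+1}*a_\mu(z)$.

Lemma A.1 now gives both bounds for dyadic $\mu$, with the exponent $\rho+k-\kappa$. For general $\mu$, take a dyadic $\mu'\in(\mu/2,\mu]$ and write $a_\mu=a_{\mu'}+\int_{\mu'}^\mu\ell_\nu\frac{d\nu}\nu$. Then use (2.3) and the pathwise bounds on $\ell_\nu$.

*Step 6: Proof of (4.5).* In case (I), we apply Lemma 4.2 to $V^{\tau,\flat}$, using (4.4) for both starting times.

In case (II), $V_\mu^{\tau,\flat}$ is multiplication by $a^\flat_\mu=\int_0^\mu\ell^\flat_\nu\frac{d\nu}\nu$, and $\mathbb E\ell^\flat_\nu=0$. Repeating Step 3 with the second bounds in (4.6) and (4.2), we obtain (4.9) for $\ell_\nu^\flat$ with an additional factor $\omega_\mu(z)$. We apply Lemma A.1 and pass to general $\mu$ as in Step 5. Then (4.3) and Lemma 2.3(1) give (4.5). ∎

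## 5 Application to time-fractional stochastic PDEs

Let $\mathcal C_\varepsilon\in\mathcal P$ be given by (3.4) with the constants of Theorem 4.3. This counterterm is deterministic and does not depend on $t$, $x$ or $u_0$. Let $u_\varepsilon=u_0+G*F_\varepsilon$ be the maximal solution of
$$
\partial_t^\alpha u_\varepsilon+(-\Delta)^{\sigma/2}u_\varepsilon=(f+\mathcal C_\varepsilon)(u_\varepsilon,\nabla u_\varepsilon)+g(u_\varepsilon)\xi_\varepsilon,\qquad u_\varepsilon(0)=u_0.
$$

**Theorem 5.1.** *Assume (A), (B) and (C). There are a random time $T_*\in(0,\infty]$ and a random distribution $u=u_0+G*F$, defined before $T_*$, with the following properties.*

1. *For all $t,\eta>0$,*
$$\lim_{\varepsilon\to0}\mathbb P\big(t<T_*,\ \|F_\varepsilon-F\|_{b,t}>\eta\big)=0.$$
*In particular, $u_\varepsilon\to u$ in probability as distributions before $T_*$, and locally uniformly on $[0,T_*)\times\mathbb T^d$ if $\beta<\sigma$.*
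2. *If $T_*<\infty$, then $\|F\|_{b,t}\to\infty$ as $t\uparrow T_*$.*
3. *The pair $(u,T_*)$ does not depend on the mollifier.*
4. *In the cases (Φ) and (K), $T_*=\infty$ almost surely.*

*Proof.* Apply Theorem 4.3 with $\kappa=\delta/2$. By a diagonal argument we find $\varepsilon_n\to0$ such that $\sum_nA_{\varepsilon_n,\varepsilon_{n+1}}<\infty$ almost surely for every integer horizon. Along this sequence the sizes are almost surely bounded and the mutual distances tend to zero. Put
$$T_*:=\sup\big\{t:\liminf_n\|F_{\varepsilon_n}\|_{b,t}<\infty\big\}.$$

Theorem 3.4(1), applied at time $0$, shows that $T_*>0$. For $t<T_*$, Theorem 3.4(2) shows first that $\|F_{\varepsilon_n}\|_{b,t}$ is eventually bounded, and then that $(F_{\varepsilon_n})$ is a Cauchy sequence. Let $F$ be its limit. If (2) failed, then Theorem 3.4(1), applied shortly before $T_*$, would contradict the definition of $T_*$.

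By Fatou's lemma, $B_\varepsilon:=\liminf_nA_{\varepsilon,\varepsilon_n}$ tends to zero in $L^1$. On $\{t<T_*\}$, Theorem 3.4(2) provides random constants $C,\eta'>0$, independent of $\varepsilon$, such that $\|F_\varepsilon-F\|_{b,t}\le CB_\varepsilon$ whenever $B_\varepsilon<\eta'$. This proves (1). For (3), choose a sequence which alternates between two mollifiers. Claim (4) follows from Theorem 3.6. ∎

In the examples we take $\sigma=2$ and a mollifier which is even in $x$. For $a\in[0,1)$ let $\xi^{(a)}$ be the Gaussian noise with covariance $|t-t'|^{-a}\delta_0(x-x')$, and let $\xi^{(1)}$ be space-time white noise. Then (A) holds with
$$\beta=\frac a\alpha+\frac d2.$$
The case $a=0$ is spatial white noise. For $a=\alpha$ the covariance is proportional to the memory kernel, as in the fluctuation–dissipation relation.

Symmetry simplifies the counterterms. By induction and reflection in $x$, a constant (4.7) vanishes if $k$ plus the number of steps with $i\neq0$ in the construction of $\tau$ is odd. We saw in Step 4 that it also vanishes if $n(\tau)$ is odd. By (3.10), only a constant remains for $f=|\nabla u|^2$, and only a multiple of $u$ remains for $f=-u^3$.

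### 5.1 The time-fractional KPZ equation

**Corollary 5.2.** *Let $a/\alpha+d/2<2$. There are constants $c_\varepsilon$ such that the solutions of*
$$\partial_t^\alpha u_\varepsilon=\Delta u_\varepsilon+|\nabla u_\varepsilon|^2-c_\varepsilon+\xi^{(a)}_\varepsilon,\qquad u_\varepsilon(0)=u_0,$$
*converge in probability in $C([0,T]\times\mathbb T^d)$ for every $T$. This includes space-time white noise on the circle for all $\alpha\in(2/3,1)$.*

*Proof.* Condition (1.3) reads $\beta<2$. Apply Theorem 5.1 in case (K). ∎

Kuo and Matetski [13] work with the Riemann–Liouville integral $I^{1-\alpha}$ of white noise, that is, its convolution in time with $t_+^{-\alpha}/\Gamma(1-\alpha)$ started at time $0$. This noise is not stationary, but it only requires a small modification.

**Corollary 5.3.** *Let $d=1$ and $\alpha\in(1/2,1)$. The conclusion of Corollary 5.2 also holds for the noise $I^{1-\alpha}(\mathbf 1_+\xi^{(1)})$.*

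*Proof.* Put $\vartheta:=2-1/\alpha\in(0,1)$ and $\beta:=\max(\vartheta+1/2,1)$. In the proof of Theorem 4.3, let the system started at $t_0$ be driven by $\Xi^{t_0}:=I^{1-\alpha}(\mathbf 1_{t>t_0}\xi^{(1)})$. In law it is again a time shift of the system started at $0$.

The variance of $\Xi^{t_0}(\psi)$ is at most that of $\Xi^{-\infty}(\psi)$, and $\Xi^{-\infty}$ is in law a multiple of $\xi^{(2\alpha-1)}$. This gives the bound in (A) and the convergence in Step 1.

For the $\flat$-estimate in Step 1 there is one new term, namely $K_\mu*\big(\mathbf 1_+(\Xi^{t_0}_\varepsilon-\Xi^0_\varepsilon)\big)(t,x)$. It vanishes for $t\le0$. Let $t>0$ and $\Lambda:=\max(\mu,\varepsilon)^s$. At time $t'$, the corresponding test function has spatial $L^2$-norm $\lesssim\mu^{-1/2}\Lambda^{-1}e^{-|t-t'|/\Lambda}$. So the variance of the new term is at most a constant times
$$\mu^{-1}\int_{-\infty}^0(\Lambda+t-t')^{-2\alpha}\,dt'\lesssim\mu^{-2\beta}(1+t^{1/s}/\mu)^{-2\vartheta}.$$
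Hence (4.5) holds for $\circ$ with every $\theta<\vartheta$.

By Lemma 3.2(3), all non-basic symbols satisfy $|\tau|\ge-2(b-1)>-\vartheta>-1$ if $\delta$ is small. So only coefficients of order $0$ are renormalised, and case (I) applies with some $\theta<\vartheta$. We use this $\theta$ in (4.5) and in Steps 4 and 6, and we use $\theta\in(1,2)$ elsewhere. The second bound in (4.6) is not needed. The remaining arguments are unchanged. ∎

### 5.2 The $\Phi^4$ equation with memory

**Corollary 5.4.** *Let $a/\alpha+d/2<3$. There are constants $c_\varepsilon$ such that the solutions of*
$$\partial_t^\alpha u_\varepsilon=\Delta u_\varepsilon-u_\varepsilon^3+c_\varepsilon u_\varepsilon+\xi^{(a)}_\varepsilon,\qquad u_\varepsilon(0)=u_0,$$
*converge in probability as distributions on $(0,\infty)\times\mathbb T^d$. For $d\le3$ this includes space-time white noise for all $\alpha\in(\frac2{6-d},1)$, and the fluctuation–dissipation noise $\xi^{(\alpha)}$ for all $\alpha\in(0,1)$.*

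*Proof.* Condition (1.3) reads $\beta<3$, and $f$ is odd. Apply Theorem 5.1 in case (Φ). ∎

### 5.3 Equations with multiplicative noise

**Corollary 5.5.** *Let $a/\alpha+d/2<2$, and let $g$ and the coefficients $f_0,f_i,f_{ij}$ be smooth. After renormalisation, the mollified solutions of*
$$\partial_t^\alpha u=\Delta u+\sum_{i,j}f_{ij}(u)\partial_iu\,\partial_ju+\sum_if_i(u)\partial_iu+f_0(u)+g(u)\xi^{(a)}$$
*converge locally uniformly in probability up to a maximal time. This includes the generalised Anderson model with spatial white noise for $d\le3$ and all $\alpha\in(0,1)$, and the generalised KPZ equation with space-time white noise for $d=1$ and $\alpha\in(2/3,1)$.*

*Proof.* Assumption (B) holds since $\beta<2$, and (C) is void. ∎

## A Auxiliary estimates

The first lemma turns moment bounds into pathwise bounds.

**Lemma A.1.** *For dyadic $\mu\le1$ let $k_\mu$ be a random periodic function which vanishes for $t\le-T$. Let $\omega_\mu$ be either $1$ or the weight of Section 4.2. Suppose that $\|k_\mu(z)\|_{L^p}\le C_p\mu^\rho\omega_\mu(z)$ for all $p<\infty$. Then, for $\kappa>0$, all moments of*
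$$A:=\sup_{\mu,z}\ \mu^{\kappa-\rho}\,|K_\mu*k_\mu|(z)/\omega_\mu(z)$$
*are bounded in terms of the constants $C_p$. If $k_\mu$ depends on a parameter, the $C_p$ are uniform in it, and $k_\mu(z)\to0$ in probability for all $\mu$ and $z$, then $A\to0$ in every $L^p$.*

*Proof.* We have $\omega_\mu(z-\mu y)\le(1+\|y\|)^\theta\omega_\mu(z)$. The kernel $(1+\|\cdot\|/\mu)^\theta K_\mu$ has bounded mass, and its periodisation is $\lesssim\mu^{-D}$. By Jensen's inequality,
$$\mathbb EA^p\lesssim\sum_\mu\mu^{\kappa p-D}\int_{[-T,T]\times\mathbb T^d}\mathbb E\Big|\frac{k_\mu(z)}{\mu^\rho\omega_\mu(z)}\Big|^p\,dz.$$
The first claim follows by taking $p>D/\kappa$, and the second by dominated convergence. ∎

The second lemma is the Liouville property used in case (K).

**Lemma A.2.** *Let $\sigma=2$. For every $M$ there is $\eta>0$ with the following property. Let $Y$ be a smooth function with bounded derivatives on a half-space $(-\infty,t]\times\mathbb R^d$, such that $\|Y\|_\infty\le M$ and $\|\nabla Y\|_\infty=1$. Then*
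$$\big\|LY-P_\nu*|\nabla Y|^2\big\|_\infty>\eta\qquad\text{for all }\nu\in(0,\eta].$$

*Proof.* Suppose that $(Y_n,\nu_n)$ is a counterexample for $\eta=1/n$. Then $\|LY_n\|_\infty\le2$, and so
$$\|\nabla_i(Y_n-p_q*Y_n)\|_\infty\lesssim q^{1-\langle i\rangle/2}.$$
For fixed $q$, all derivatives of $p_q*Y_n$ are bounded uniformly in $n$. Hence $Y_n$ and $\nabla Y_n$ are uniformly equicontinuous. It follows that $\|LY_n-|\nabla Y_n|^2\|_\infty\to0$.

After a translation we may assume that $|\nabla Y_n(0)|\ge1/2$, and we restrict $Y_n$ to $\{t\le0\}$. A subsequence converges locally uniformly, together with the gradients, to a bounded continuous function $Y$ which is not constant.

By convexity of the exponential, $Le^{Y_n}\le e^{Y_n}(LY_n-|\nabla Y_n|^2)$. Thus $LY_n\ge-o(1)$ and $Le^{Y_n}\le o(1)$ uniformly. Integrating along the semigroup and passing to the limit, we get
$$p_q*Y\le Y,\qquad p_q*e^Y\ge e^Y\qquad\text{for all }q>0.$$

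By scaling, $\|p_q(z-\cdot)-p_q(z'-\cdot)\|_{L^1}\to0$ as $q\to\infty$ for all $z,z'$. The first inequality therefore implies $p_q*(Y-\inf Y)\to0$ pointwise. As $Y$ is bounded, it follows that $p_q*e^Y\to e^{\inf Y}$. The second inequality now gives $Y\le\inf Y$, a contradiction. ∎

## References

[1] R. M. Blumenthal, R. K. Getoor. Some theorems on stable processes. *Trans. Amer. Math. Soc.* 95 (1960).

[2] J. Bonart, L. F. Cugliandolo, A. Gambassi. Critical Langevin dynamics of the O(N) Ginzburg–Landau model with correlated noise. *J. Stat. Mech.* (2012), P01014.

[3] Y. Bruned, A. Chandra, I. Chevyrev, M. Hairer. Renormalising SPDEs in regularity structures. *J. Eur. Math. Soc.* 23 (2021).

[4] A. Chandra, L. Ferdinand. A flow approach to the generalized KPZ equation. arXiv:2402.03101.

[5] A. Chandra, A. Moinat, H. Weber. A priori bounds for the $\Phi^4$ equation in the full sub-critical regime. arXiv:1910.13854.

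[6] Z.-Q. Chen, K.-H. Kim, P. Kim. Fractional time stochastic partial differential equations. *Stochastic Process. Appl.* 125 (2015).

[7] P. Duch. Flow equation approach to singular stochastic PDEs. arXiv:2109.11380.

[8] P. Duch, M. Gubinelli, P. Rinaldi. Parabolic stochastic quantisation of the fractional $\Phi^4_3$ model in the full subcritical regime. arXiv:2303.18112.

[9] M. Gubinelli, P. Imkeller, N. Perkowski. Paracontrolled distributions and singular PDEs. *Forum Math. Pi* 3 (2015).

[10] M. Gubinelli, N. Perkowski. KPZ reloaded. *Comm. Math. Phys.* 349 (2017).

[11] M. Hairer. A theory of regularity structures. *Invent. Math.* 198 (2014).

[12] M. Hairer, R. Steele. The BPHZ theorem for regularity structures via the spectral gap inequality. *Arch. Ration. Mech. Anal.* 248 (2024).

[13] M.-W. Kuo, K. Matetski. Space-time fractional stochastic Burgers-type equation. arXiv:2609.20599.

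[14] A. Kupiainen. Renormalization group and stochastic PDEs. *Ann. Henri Poincaré* 17 (2016).

[15] P. Linares, F. Otto, M. Tempelmayr, P. Tsatsoulis. A diagram-free approach to the stochastic estimates in regularity structures. arXiv:2112.10739.

[16] M. M. Meerschaert, A. Sikorskii. *Stochastic Models for Fractional Calculus.* De Gruyter, 2012.

[17] J. B. Mijena, E. Nane. Space-time fractional stochastic partial differential equations. *Stochastic Process. Appl.* 125 (2015).

[18] A. Moinat, H. Weber. Space-time localisation for the dynamic $\Phi^4_3$ model. *Comm. Pure Appl. Math.* 73 (2020).

[19] D. Nualart. *The Malliavin Calculus and Related Topics.* 2nd ed., Springer, 2006.

[20] F. Otto, H. Weber. Quasilinear SPDEs via rough paths. *Arch. Ration. Mech. Anal.* 232 (2019).

[21] D. J. Prömel, M. Trabs. Paracontrolled distribution approach to stochastic Volterra equations. *J. Differential Equations* 302 (2021).

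[22] J. Sauer, R. Steele. Pathwise global-in-time existence for the generalised KPZ equation in the full subcritical regime. arXiv:2609.09096.

[23] S. Zhang, Z. Yin. Singular stochastic heat equations with fractional memory. arXiv:2610.23189.

[24] X. Zhang, R. Zhu, X. Zhu. Singular HJB equations with applications to KPZ on the real line. *Probab. Theory Related Fields* 183 (2022).

[25] V. M. Zolotarev. *One-dimensional Stable Distributions.* American Mathematical Society, 1986.
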